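\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\J{\mathcal{J}}
\def\d{\delta}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\td}{tr.deg}

\begin{document}

\title[Complexity of typical dispersing billiards]
{Bounded Complexity for Typical Dispersing Billiards in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a dispersing billiard with finite horizon on the
$d$--dimensional torus and the trajectories which graze its scatterers.
We show that on a typical table no trajectory has more than $2d-2$
tangencies, and that the singularities cross like coordinate hyperplanes.
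This proves the bounded complexity conjecture of B\'alint and T\'oth, with
the optimal bound $4^{d-1}$. Together with their theorem it gives
exponential decay of correlations for typical tables in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be the billiard map on the torus $\R^d/\Z^d$, $d\ge2$, with
finitely many disjoint, smooth, strictly convex scatterers and finite
horizon. The map is discontinuous along the trajectories which graze a
scatterer, so $T^n$ may cut a small neighborhood of a phase point into many
pieces. The largest number of pieces is the {\em complexity} $K_n$. The
statistical theory of $T$ requires $K_n$ to grow more slowly than the
expansion of $T^n$. How often can one trajectory graze, and how large is
$K_n$, on a typical table? B\'alint and T\'oth conjectured that $K_n$ is
typically bounded \cite{BT1,BT2}.

Our main result is a sharp form of this conjecture (Theorem \ref{main}).
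On a typical table the tangencies of each trajectory are in general
position. Hence there are at most $2d-2$ of them, and
$K_n\le4^{d-1}$ for all $n$. Typical is meant both in the sense of Baire
category and in the sense of prevalence, in each class $C^r$,
$3\le r\le\infty$. Next we show that any prescribed exponential bound on
$K_n$ holds on an open and dense set of tables. Finally we deduce
exponential decay of correlations for typical tables.

A related idea appears in the work of Bundfuss, Kr\"uger and Troubetzkoy on
diffeomorphisms with holes \cite{BKT}. An orbit which avoids a hole does
not depend on where the boundary of the hole is. They can therefore slide
each face of a hole until it misses a given set of orbits of small
dimension, and compactness makes the resulting finiteness property stable.
A scatterer which is only grazed acts as a hole, since it does not deflect
the trajectory. So each tangency should cost one of the $2d-2$ dimensions
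of the space of trajectories. The difficulty is that a trajectory may
return to the point which it has grazed and be reflected there, and then
the boundary cannot be moved without moving the trajectory. We count
dimensions by transcendence degrees, and show that the returns of a grazing
trajectory are nested like parentheses. The count can then be made from the
inside out.

In the plane $K_n$ grows at most linearly on every table with finite
horizon \cite{BSC}, and Young proved exponential decay of correlations
\cite{Y}. In higher dimensions the singularities have a much worse geometry
\cite{BCST}. B\'alint and T\'oth proved exponential decay under a hypothesis
on $K_n$ \cite{BT1}, and later showed that this hypothesis fails for some
tables in dimension three \cite{BT2}; see also the survey \cite{Sz}. To our
knowledge the conjecture has remained open even for $d=2$, where bounded
complexity is the hypothesis under which Demers and Korepanov obtain
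super-polynomial mixing for the measure of maximal entropy \cite{DK}. The
closest earlier results are those of Petkov and Stoyanov on generic domains
in $\R^d$ \cite{St,PS}: periodic rays neither graze nor reflect twice at one
point. From them we take the use of jets at several points and the
observation that the normal at a reflection is determined by the
neighboring points. Generic bounds on complexity for piecewise expanding
maps are due to Cowieson \cite{Co}. Our function $\d$ is a predimension in
the sense of Hrushovski \cite{Hr}, like the one used for generic curves in
\cite{CHKP}.

\section{Definitions}\label{def}

Fix $d\ge2$, $m\ge1$ and $3\le r\le\infty$. We describe convex bodies by
their support functions. Let $h\in C^r(S^{d-1})$ and let $H$ be its
extension which is positively homogeneous of degree one. If $D^2H(\nu)$ is
positive definite on $\nu^\perp$ for all $\nu\in S^{d-1}$, then $h$ is the
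support function of a convex body with $C^r$ boundary of positive
curvature, and all such bodies arise in this way \cite[\S2.5]{Sc}. The
boundary point with outer normal $\nu$ is $q=\nabla H(\nu)$. The symmetric
matrix $B=D^2H(\nu)$ annihilates $\nu$, and on $\nu^\perp$ it is the
inverse of the shape operator. We call $(q,\nu,B)$ the {\em jet} of the
boundary at $q$. For fixed $\nu$ the pair $(q,B)$ is linearly equivalent to
the $2$--jet of $h$ at $\nu$, and ranges over a vector space of dimension
$$e:=d+f,\qquad\text{where } f:=d(d-1)/2 .$$

Take $m$ such bodies and call their translates by $\Z^d$ {\em scatterers}.
They form a {\em table} if the scatterers are pairwise disjoint and the
horizon is finite, i.e.~every line meets the interior of a scatterer. By
compactness there is then an $L$ such that every segment of length $L$ does
so, on this table and on all nearby ones. The tables form an open subset of
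$C^r(S^{d-1})^m$.

We call a set of tables {\em typical} if its complement is covered by
countably many closed sets, each of which meets all translates of some
finite dimensional subspace in sets of zero Lebesgue measure. A typical set
is residual, and it is prevalent in the sense of \cite{HSY}.

We draw trajectories in $\R^d$. The contacts of a trajectory with the
scatterers, including the grazing ones, are indexed by $i\in\Z$. Let
$(q_i,\nu_i,B_i)$ be the jet at the $i$th contact and $v_i$ the unit vector
along the {\em link} from $q_i$ to $q_{i+1}$. Then
\begin{equation}\label{law}
v_i=v_{i-1}-2\la v_{i-1},\nu_i\ra\nu_i,\qquad
\la v_{i-1},\nu_i\ra\le0\le\la v_i,\nu_i\ra .
\end{equation}
The index $i$ is a {\em tangency} if $\la v_i,\nu_i\ra=0$ and a
{\em reflection} otherwise. A reflection is {\em perpendicular} if
$v_i=\nu_i$. The billiard map $T$ sends $(q_i,v_i)$ to $(q_{i+1},v_{i+1})$,
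modulo $\Z^d$.

A phase point $x$ is {\em $n$--regular} if none of $x,Tx,\dots,T^nx$ is a
tangency. Its {\em itinerary} is the sequence of scatterers hit at the
times $1,\dots,n$. Let $K_n(x)$ be the number of itineraries of
$n$--regular points which occur in every neighborhood of $x$, and let
$K_n:=\sup_xK_n(x)$. One can count instead the connected components of the
set of $n$--regular points which have $x$ in their closure. We denote the
resulting supremum by $K_n'$. Our main theorem covers both definitions.

\section{Tangencies in general position}

The first order variations of a trajectory are its {\em Jacobi fields}. On
the $i$th link such a field is an affine function $J(t)\in v_i^\perp$ of
arc length. It passes through a tangency unchanged; in other words we
ignore the scatterers which are only grazed. At a reflection
\begin{equation}\label{jac}
J_+=\rho J_-,\qquad J_+'=\rho J_-'+\Theta J_+,\qquad
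\Theta=2\la v_i,\nu_i\ra P^*B_i^{-1}P,
\end{equation}
where $\rho$ is the mirror reflection in $\nu_i^\perp$ and
$P:v_i^\perp\to\nu_i^\perp$ is the projection along $v_i$ (see for example
\cite{BCST}). The operator $\Theta$ is positive definite. The Jacobi fields
form a vector space $\J$ of dimension $2d-2$.

For a tangency $i$ let $E_i:\J\to v_i^\perp$ be the evaluation at $q_i$,
and put
$$\ell_i(J):=\la E_iJ,\nu_i\ra .$$
We say that the tangencies of a trajectory are in {\em general position} if
the functionals $\ell_i$ are linearly independent. In this case there are
at most $2d-2$ of them.

\begin{lemma}\label{conj}
For two different tangencies $a,b$ the map
$(E_a,E_b):\J\to v_a^\perp\oplus v_b^\perp$ is an isomorphism.
\end{lemma}

\begin{proof}
The function $\la J,J'\ra$ has derivative $|J'|^2$ on the links and does
not decrease at reflections. If $J$ vanishes at $q_a$ and at $q_b$, then
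$J'=0$ between them, and hence $J=0$. The two spaces have the same
dimension.
\end{proof}

A {\em piece} of a trajectory is a finite part of it whose ends are off the
scatterers. We identify the pieces near a given one with the oriented lines
which carry their first links.

\begin{theorem}\label{local}
Suppose that a piece has $k$ tangencies and that they are in general
position. Then the nearby pieces are parametrized homeomorphically by the
points $(u_1,\dots,u_k,y)$ of a neighborhood of $0$ in
$\R^k\times\R^{2d-2-k}$, in such a way that the $j$th grazed scatterer is
missed, grazed or hit according as $u_j>0$, $u_j=0$ or $u_j<0$.
\end{theorem}

\begin{proof}
We may assume $k\ge1$, and we number the tangencies $1,\dots,k$ in this
proof. Let $w=(q,v)$ be a unit tangent vector to the $j$th grazed scatterer
near the point of tangency, and $\nu$ the normal at $q$. Such vectors form
a manifold of dimension $2d-3$. For small $u$ we define an incoming line
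$\Lambda_j^-(w,u)$ and an outgoing line $\Lambda_j^+(w,u)$. If $u\ge0$,
both pass through $q+u\nu$ with direction $v$. If $u\le0$, they pass
through $q$ with directions $v\cos u\mp\nu\sin u$, the upper sign belonging
to $\Lambda_j^+$. Thus $u$ is either the distance to the scatterer or minus
the angle of impact, and the line $\Lambda_j^-(w,u)$ determines $(w,u)$.

The maps $\Lambda_j^\pm$ and their derivatives in $w$ are continuous. At
$u=0$ the two maps coincide. Their derivative in $w$ is injective, because
the curvature is positive, and its image is $\ker\ell_j$.

Let $\Phi_j$ be the local diffeomorphism of the space of lines given by the
reflections between the tangencies $j$ and $j+1$. Choose a smooth map $Y$
from the lines near the first tangency to $\R^{2d-2-k}$ which vanishes on
our piece, and whose differential completes $\ell_1,\dots,\ell_k$ to a
basis of $\J^*$. Consider the equations
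\begin{gather*}
\Phi_j\big(\Lambda_j^+(w_j,u_j)\big)=\Lambda_{j+1}^-(w_{j+1},u_{j+1}),
\qquad 1\le j<k,\\
Y\big(\Lambda_1^-(w_1,u_1)\big)=y .
\end{gather*}
These are $(2d-3)k$ equations for as many unknowns $(w_1,\dots,w_k)$. At
$(u,y)=0$ an element of the kernel of the Jacobian is a Jacobi field
annihilated by all the $\ell_j$ and by $dY$, so it is zero. By the implicit
function theorem with a continuous parameter, there is a continuous
solution for all small $(u,y)$. The line $\Lambda_1^-(w_1,u_1)$ determines
the piece, and the piece determines $(u,y)$. So the map from $(u,y)$ to the
piece is continuous and injective. By invariance of domain it is a
homeomorphism onto an open set.
\end{proof}

\begin{proposition}\label{bound}
If the tangencies of every trajectory are in general position, then
$K_n\le4^{d-1}$ and $K_n'\le4^{d-1}$ for all $n$.
\end{proposition}

\begin{proof}
Given $x$, take a piece of its trajectory which begins just before $x$ and
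is longer than $(n+1)L$. It has $k\le2d-2$ tangencies. The phase points
near $x$ correspond to a cube in the coordinates of Theorem \ref{local}, or
to the half $u_1\le0$ of it if $x$ is a tangency. The hyperplanes $u_j=0$
cut this set into at most $2^k$ open parts, whose union is dense. Each part
is connected, consists of $n$--regular points and has a single itinerary.
\end{proof}

\begin{example}\label{sharp}
For a suitable $m$ there is a nonempty open set of tables which have a
trajectory with $2d-2$ tangencies, and for which $K_n\ge4^{d-1}$ whenever
$n\ge2d-2$.
\end{example}

\begin{proof}
On any table take a link with direction $v$ which joins two reflections.
Add $2d-2$ small balls which touch it at different points, with normals
running twice through an orthonormal basis of $v^\perp$. A basis vector
$\nu$ gives the functionals $\la J(0)+tJ',\nu\ra$ for two values of $t$, so
the tangencies are in general position. A transverse intersection persists,
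hence all nearby tables have such a link. By Theorem \ref{local} each of
the $4^{d-1}$ subsets of the added scatterers is hit by an open set of
lines accumulating on this link.
\end{proof}

\section{On a transcendental table tangencies are in general position}

We call a table {\em transcendental} if for every $s$, and all $s$ boundary
points which are distinct modulo $\Z^d$, the coordinates of their jets
generate a field of transcendence degree at least $es$ over $\Q$. We will
see in section \ref{gen} that this property is typical. In this section we
fix a transcendental table and a trajectory with at least one tangency.

We write $i\sim j$, and call $i$ and $j$ {\em equivalent}, if
$q_i-q_j\in\Z^d$. In this case $\nu_i=\nu_j$ and $B_i=B_j$. A {\em pair}
consists of two different equivalent indices. For a finite interval $I$ of
indices let $F_I$ be the field generated by the coordinates of the jets
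$(q_i,\nu_i,B_i)$, $i\in I$. Let $s(I)$ be the number of equivalence
classes which meet $I$, and $\tau(I)$ the number of tangencies in $I$. Put
$$\d(I):=\td F_I-e\,s(I).$$
Our assumption on the table says that
\begin{equation}\label{pos}
\d(I)\ge0\quad\text{for all } I .
\end{equation}

We say that a vector, a line or a subspace is {\em defined over} a field
$F$ if it can be given by coordinates algebraic over $F$. An object
{\em needs at most $p$ parameters} over $F$ if adjoining its coordinates
raises the transcendence degree by at most $p$. A point on a line defined
over $F$ needs at most one parameter. A unit vector in a $k$--dimensional
subspace defined over $F$ needs at most $k-1$. Once $\nu_i$ is known, $B_i$
needs at most $f$. We always charge $f$ for it without further mention.
Thus each class contributes to $\d$ the number of parameters used for its
point and its normal, minus $d$.

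\subsection{Counting parameters}

For $I=[a,b]$, $a<b$, let $I^\circ:=[a+1,b-1]$. The {\em corners} of $I$ are
$a$, $b$ and the reflections in $I^\circ$. From $q_a$ to $q_b$ the
trajectory is the polygon through the corners. So the positions of the
corners determine the directions $v_a,\dots,v_{b-1}$. By \eqref{law} they
also determine the normal at each reflection in $I^\circ$, which is
parallel to $v_i-v_{i-1}$.

\begin{lemma}\label{between}
If $i<j$ and $i\sim j$, then there is a reflection strictly between $i$ and
$j$.
\end{lemma}

\begin{proof}
Otherwise $v_i=v_{j-1}$, and \eqref{law} with $\nu_i=\nu_j$ shows that $i$
and $j$ are tangencies. Then $v_j=v_i$, and the trajectory is a straight
line which is closed on the torus. This contradicts the finite horizon.
\end{proof}

The next lemma is the place where a grazed scatterer is treated as a hole.

\begin{lemma}\label{ext}
Suppose that $I$ has at least two elements or consists of a perpendicular
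reflection, and let $j\notin I$ be adjacent to $I$. Then $q_j$ lies on a
line defined over $F_I$, and $\d(I\cup\{j\})\le\d(I)$. If $j$ is a tangency
which is not equivalent to an index of $I$, then
$\d(I\cup\{j\})\le\d(I)-1$.
\end{lemma}

\begin{proof}
By \eqref{law} the directions of the two links which leave $I$ are defined
over $F_I$. If $j$ is equivalent to an index of $I$, neither $F_I$ nor
$s(I)$ changes. Otherwise $q_j$ needs at most one parameter and $\nu_j$ at
most $d-1$. At a tangency $\nu_j$ is orthogonal to the link and needs at
most $d-2$.
\end{proof}

\begin{lemma}\label{poly}
Let $I=[a,b]$ contain no pair, except possibly $\{a,b\}$. If
$(\nu_a,\nu_b)$ needs at most $p$ parameters over $F_{I^\circ}(q_a,q_b)$,
then $\d(I)\le p-\tau(I^\circ)$.
\end{lemma}

\begin{proof}
We use $d$ parameters for the position of each class of corners. The
normals at the reflections in $I^\circ$ then need none. Each tangency in
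$I^\circ$ needs one parameter for its position on a side of the polygon and
$d-2$ for its normal, and so contributes at most $-1$. It remains to adjoin
$\nu_a$ and $\nu_b$.
\end{proof}

\subsection{Returns are nested}

We call $I=[a,b]$ {\em anchored} if each of $a$ and $b$ is equivalent to an
index of $I^\circ$.

\begin{lemma}\label{anch}
If $I$ is anchored, then $\d(I)=0$ and $I$ contains no tangency.
\end{lemma}

\begin{proof}
Every class which meets $I$ meets $I^\circ$. Let $\mathcal R$ be the set of
those classes which contain a reflection in $I^\circ$, and $\mathcal G$ the
set of the others. Fix one lift to $\R^d$ of the point of each class, and
call it the position of the class.

In each class of $\mathcal G$ choose a tangency $i\in I^\circ$. It lies
between consecutive corners $i^-,i^+$, so
\begin{equation}\label{convex}
q_i=(1-t_i)q_{i^-}+t_iq_{i^+},\qquad 0<t_i<1 .
\end{equation}
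By Lemma \ref{between} there is a reflection in $I^\circ$. Hence at least
one of $i^-,i^+$ is such a reflection, and its class is in $\mathcal R$.
The equations \eqref{convex} therefore form a linear system $x=Mx+z$ for
the positions $x$ of the classes of $\mathcal G$, in which $M$ is
nonnegative with all row sums less than one. The entries of $M$ and $z$ lie
in the field generated by the $t_i$ and the positions of the classes of
$\mathcal R$. Since $1-M$ is invertible, all positions lie in this field.
The normals of the classes of $\mathcal R$ are defined over it, and each of
the other normals needs at most $d-2$ parameters. Thus
$\d(I)\le-\sharp\mathcal G$. By \eqref{pos}, $\mathcal G$ is empty,
$\d(I)=0$, and the $d\,s(I)$ coordinates of the positions are algebraically
independent over $\Q$.

Suppose that $t\in I$ is a tangency. There is a reflection $j\in I^\circ$
with $j\sim t$. Let $j^-,j^+$ be the corners next to $j$, and let $c\ne t$
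be an end of the side of the polygon which contains $t$. Since
$\nu_t=\nu_j$ is orthogonal to this side,
\begin{equation}\label{rel}
\Big\la q_c-q_t,\ \frac{q_{j^-}-q_j}{|q_{j^-}-q_j|}
+\frac{q_{j^+}-q_j}{|q_{j^+}-q_j|}\Big\ra=0 .
\end{equation}
Each point in \eqref{rel} is the position of its class plus a fixed integer
vector, so we can regard the left side as a function of the positions. By
Lemma \ref{between} none of $c,j^-,j^+$ is equivalent to $j$. Hence this
function is real analytic off two affine subspaces of codimension $d\ge2$,
whose complement is connected. It becomes positive if the position of the
class of $j$ is moved far away while the others are kept fixed. Its zero
set is thus a nowhere dense semialgebraic set defined over $\Q$, and lies
in a proper algebraic subset defined over $\Q$. This contradicts the
algebraic independence of the positions.
\end{proof}

\begin{proposition}\label{nest}
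No interval is anchored. Consequently a class has at most two elements, and
of any two different pairs one lies strictly between the indices of the
other.
\end{proposition}

\begin{proof}
Suppose that $[a,b]$ is anchored, and let $t$ be a tangency. By Lemma
\ref{anch}, $t\notin[a,b]$. Reversing time if necessary we assume $t>b$.
Let $b'$ be the largest index in $[b,t]$ which is equivalent to an index of
$[a,b'-1]$. Since $a$ is equivalent to an index of $[a+1,b-1]$, the
interval $[a,b']$ is again anchored. So $\d([a,b'])=0$ and $b'<t$. In
particular $t$ is not equivalent to an index of $[a,t-1]$. Lemma \ref{ext}
gives $\d([a,t])\le-1$, which contradicts \eqref{pos}.

If $i<j<l$ were equivalent, $[i,l]$ would be anchored. If $i<j$ and $i'<j'$
were pairs with $i<i'$ and $j<j'$, then $[i,j']$ would be anchored.
\end{proof}

In particular the trajectory is not periodic on the torus. We now show that
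a single return uses up half of the $2d-2$ dimensions.

\begin{lemma}\label{half}
1) If the trajectory has no perpendicular reflection and $I$ contains a
pair, then $\d(I)\le d-1-\tau(I)$.

2) If $0$ is a perpendicular reflection, then no two nonnegative indices
form a pair, and $\d([0,b])\le d-1-\tau([0,b])$ for all $b\ge0$.
\end{lemma}

\begin{proof}
1) We first show that if a pair $i<j$ consists of two tangencies, then
$v_i$ and $v_j$ are not parallel. If $v_j=v_i$ the trajectory is periodic.
If $v_j=-v_i$, then by reversibility $v_{i+t}=-v_{j-1-t}$ for all $t$. For
odd $j-i$ this is absurd, and for even $j-i$ it makes $(i+j)/2$ a
perpendicular reflection. It follows that for every pair $i<j$, once $v_i$
and $v_{j-1}$ are known, the common normal needs at most $d-1-\theta$
parameters, where $\theta$ is the number of tangencies among $i$ and $j$.

By Proposition \ref{nest} the pairs in $I$ are nested. For the interval
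spanned by the innermost one, the inequality follows from Lemma \ref{poly}.
We enlarge this interval step by step. An index which belongs to no pair in
$I$ is added by Lemma \ref{ext}. The indices of a pair $i<j$ are added
together, when the current interval is $[i+1,j-1]$. At this moment $v_i$
and $v_{j-1}$ are known, $q_i$ needs at most one parameter, and $q_j$ is an
integer translate of $q_i$. So $\d$ drops by at least $\theta$. At every
step $\d$ drops by at least the number of tangencies added.

2) By reversibility $q_{-i}=q_i$ for all $i$. A pair $0\le i<j$ would give
three equivalent indices $-j,i,j$. Since $\d(\{0\})\le d-1$, the inequality
follows from Lemma \ref{ext}.
\end{proof}

\subsection{Independence}

\begin{theorem}\label{indep}
On a transcendental table the tangencies of every trajectory are in general
position.
\end{theorem}

\begin{proof}
Suppose that there is a relation $\sum c_i\ell_i=0$ with finitely many
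nonzero coefficients, and at least one. We will find an interval which
violates \eqref{pos}.

First we assume that there is no perpendicular reflection. Let $k$ be the
number of nonzero coefficients, $a$ and $b$ the first and the last of their
indices, and $I=[a,b]$. Since $\ell_a\ne0$, Lemma \ref{conj} gives $k\ge3$.
Clearly $\tau(I^\circ)\ge k-2$.

We identify $\J$ and its dual with $v_a^\perp\oplus v_b^\perp$ by means of
$(E_a,E_b)$. Then $\ell_a=(\nu_a,0)$ and $\ell_b=(0,\nu_b)$. By
\eqref{jac}, the vector which represents $\ell_i$ for a tangency
$i\in I^\circ$ is defined over
$$F:=F_{I^\circ}(q_a,q_b).$$
So the relation puts $(c_a\nu_a,c_b\nu_b)$ in a subspace $W$ of dimension
at most $k-2$ which is defined over $F$. The line spanned by this vector
determines $\nu_a$ and $\nu_b$ up to signs. Therefore
\begin{equation}\label{ends}
(\nu_a,\nu_b)\ \text{ needs at most $k-3$ parameters over } F .
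\end{equation}

By Proposition \ref{nest} at most one of $a,b$ is equivalent to an index of
$I^\circ$. Let $I'$ be $I^\circ$ together with this end, if there is one.
If $I'$ contains no pair, then $I'=I^\circ$, and Lemma \ref{poly} with
\eqref{ends} gives
$$\d(I)\le(k-3)-(k-2)<0 .$$
If $I'$ contains a pair, then $\d(I')\le d-1-(k-2)$ by Lemma \ref{half}.
The indices of $I\setminus I'$ lie in $\kappa$ classes which do not meet
$I'$, where $\kappa$ is $1$ or $2$. By Lemma \ref{ext} their positions need
at most $\kappa$ parameters over $F_{I'}$. The field obtained by adjoining
them contains $F$, so \eqref{ends} gives
\begin{align*}
\d(I)&\le d-1-(k-2)+\kappa+(k-3)-\kappa d\\
&=(1-\kappa)(d-1)-1<0 .
\end{align*}

Now we assume that $0$ is a perpendicular reflection, so that the
trajectory retraces itself. Measuring arc length from $q_0$, the map
$\sigma J(t):=J(-t)$ is an involution of $\J$, and
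$\ell_{-i}=\ell_i\circ\sigma$. Thus $\sum c_{-i}\ell_i=0$ as well. The sum
or the difference of the two relations is nontrivial, and it has the form
$$\sum_{0<i\le b}c_i'(\ell_i\pm\ell_{-i})=0,\qquad c_b'\ne0,$$
with the same sign in all terms. Let $k$ be the number of nonzero $c_i'$.
We identify $\J$ and its dual with $v_b^\perp\oplus v_{-b}^\perp$. Then
$\ell_b\pm\ell_{-b}=(\nu_b,\pm\nu_b)$ lies in the span of $k-1$ vectors
defined over $F_{[0,b-1]}(q_b)$. Hence $k\ge2$, and $\nu_b$ needs at most
$k-2$ parameters over this field. The interval $[0,b-1]$ contains at least
$k-1$ tangencies and no index equivalent to $b$. Lemmas \ref{ext} and
\ref{half} give
$$\d([0,b])\le d-1-(k-1)+1+(k-2)-d<0 .\qedhere$$
\end{proof}

\section{Genericity results}\label{gen}

\subsection{Typical tables}

\begin{lemma}\label{typ}
The set of transcendental tables is typical.
\end{lemma}

\begin{proof}
Modulo $\Z^d$ a boundary point is given by the number
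$\alpha\in\{1,\dots,m\}$ of its body and by its normal $\nu$. Fix $s$ and
$\alpha_1,\dots,\alpha_s$. The $s$--tuples of jets form a real algebraic
manifold defined over $\Q$. A tuple of transcendence degree less than $es$
lies in an algebraic subset of this manifold which is defined over $\Q$ and
has dimension less than $es$. There are countably many such subsets, and
each is a finite union of smooth manifolds. So the offending tuples are
covered by countably many smooth maps
$$[0,1]^D\ni z\mapsto\big(q_j(z),\nu_j(z),B_j(z)\big)_{j\le s},
\qquad D<es,$$
such that for each $z$ the couples $(\alpha_j,\nu_j(z))$ are distinct.

Fix one of these maps. Let $\mathcal B$ be the set of all
$h=(h_1,\dots,h_m)\in C^r(S^{d-1})^m$ such that for some $z$
\begin{equation}\label{bad}
\nabla H_{\alpha_j}(\nu_j(z))=q_j(z),\quad
D^2H_{\alpha_j}(\nu_j(z))=B_j(z)\qquad(j\le s).
\end{equation}
It is closed, since the cube is compact. Let $V$ be the space of
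$m$--tuples of polynomials on the sphere of degree at most $3s$. By Hermite
interpolation such polynomials have arbitrary $2$--jets at any $s$ distinct
points. Fix $h$. For each $z$ the condition that $h+v$ satisfies
\eqref{bad} consists of $es$ independent affine equations for $v\in V$.
Since $r\ge3$, they depend on $z$ in a $C^1$ way. The solutions $(z,v)$
therefore form a $C^1$ affine bundle over the cube, of total dimension
$D+\dim V-es<\dim V$. Its projection to $V$, which is
$\{v:h+v\in\mathcal B\}$, has measure zero.
\end{proof}

\begin{theorem}\label{main}
Let $d\ge2$ and $3\le r\le\infty$. A typical $C^r$ table has the following
properties.
\begin{enumerate}
\item Every trajectory has at most $2d-2$ tangencies, and they are in
general position. In particular no periodic trajectory grazes.
\item $K_n\le4^{d-1}$ and $K_n'\le4^{d-1}$ for all $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
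Combine Lemma \ref{typ}, Theorem \ref{indep} and Proposition \ref{bound}.
\end{proof}

\noindent
Remark: by Example \ref{sharp} neither bound can be lowered. Since the
spaces $V$ consist of polynomials, Fubini's theorem shows that the
conclusion also holds almost surely for a random table whose coefficients
in spherical harmonics are independent and have densities. This includes
random real analytic tables.

\subsection{Open sets of tables}

\begin{lemma}\label{open}
Suppose that no trajectory of a given table has more than $2d-2$
tangencies, and let $N>0$. Then there are $\eta>0$ and a neighborhood of
the table in which every part of a trajectory of length at most $N$ has at
most $2d-2$ contacts with $\la v_i,\nu_i\ra<\eta$.
\end{lemma}

\begin{proof}
Otherwise there are tables converging to the given one, and on them parts
of trajectories of length at most $N$ with $2d-1$ contacts at which
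$\la v_i,\nu_i\ra$ tends to zero. The scatterers are uniformly separated,
so the number of contacts is bounded. After translating by $\Z^d$ and
passing to a subsequence, the contact points converge. The limit is a
polygon which enters no scatterer of the given table and satisfies
\eqref{law}. It is thus part of a trajectory, and it has at least $2d-1$
tangencies.
\end{proof}

\begin{theorem}\label{dense}
For every $\lambda>1$ the set of tables with $K_n=o(\lambda^n)$ contains an
open and dense set, which includes all transcendental tables.
\end{theorem}

\begin{proof}
The line on which a trajectory leaves a scatterer depends continuously on
the line on which it approaches, whether the scatterer is missed, grazed or
hit. Hence, on any table, the itinerary of an $n$--regular point near $x$
is determined by which of the scatterers grazed by the trajectory of $x$ it
hits. So $K_n(x)\le2^\tau$, where $\tau$ is the number of tangencies of
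that trajectory up to length $(n+1)L$. In the neighborhood of a
transcendental table given by Lemma \ref{open} we have
$$\tau\le(2d-2)\big((n+1)L/N+1\big).$$
It suffices to choose $N$ with $4^{(d-1)L/N}<\lambda$.
\end{proof}

\subsection{Decay of correlations}

Let $\mu$ be the Liouville probability measure of $T$. We use the following
theorem of B\'alint and T\'oth \cite{BT1}. Consider a table with $C^3$
scatterers and finite horizon, and let $\lambda>1$ be the minimal rate of
expansion of $T$; it is bounded away from $1$ in terms of the smallest
curvature and the shortest free path. If $K_n=o(\lambda^n)$, then $(T,\mu)$
has {\em exponential decay of correlations}: for H\"older continuous
$\varphi,\psi$ there are $C>0$ and $\gamma<1$ with
$$\Big|\int\varphi\cdot\psi\circ T^n\,d\mu
-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le C\gamma^n
\qquad\text{for all } n\ge0 .$$

\begin{theorem}\label{mix}
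Let $d\ge2$ and $3\le r\le\infty$. The set of $C^r$ tables with exponential
decay of correlations is typical, and it contains an open and dense set.
\end{theorem}

\begin{proof}
The first statement follows from Theorem \ref{main}. Near any
transcendental table the rate of expansion is at least some fixed
$\lambda>1$, so the second follows from Theorem \ref{dense}.
\end{proof}

In the plane Theorem \ref{mix} is contained in Young's theorem, but
Theorem \ref{main} has a different consequence there. Demers and Korepanov
proved that for a planar table with finite horizon and bounded complexity
the sparse recurrence condition of Baladi and Demers \cite{BD} holds, and
the measure of maximal entropy has super-polynomial decay of correlations
for H\"older observables \cite{DK}. By Theorem \ref{main} these conclusions
hold for typical planar tables.

\medskip\noindent
Remark: Lemma \ref{typ} needs the freedom to move the boundary
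independently at any finite number of points. Our proof therefore says
nothing about a fixed finite dimensional family, such as the tables whose
scatterers are balls. We do not know whether almost every such table has
bounded complexity.

\end{document}
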